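# Kato's congruences for elliptic curves over the false Tate curve extension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Non-commutative Iwasawa theory predicts congruences modulo $p^{2n}$ between the $p$-adic $L$-functions of the twists of an elliptic curve by representations of $\mathrm{Gal}(\mathbb Q(\mu_{p^n},m^{1/p^n})/\mathbb Q)$. We prove them for $p=3$ and all $m$ and $n$, with Néron periods, assuming that the mod $p$ representation is surjective and that $\mu=0$. For $p\ge5$ we prove them under one further inequality from the Bloch–Kato conjecture, which involves neither $m$ nor $n$. We deduce the existence of non-commutative $p$-adic $L$-functions for certain curves without complex multiplication. The method adapts Shah's trace criterion for Euler system norm relations to base change.

## 1. Introduction

### The problem

Let $p$ be an odd prime and fix $\mathbb C\simeq\overline{\mathbb Q}_p$. Let $E/\mathbb Q$ be an elliptic curve of conductor $N$, with good ordinary reduction at $p$, unit root $\alpha$, and Néron periods $\Omega_+\in\mathbb R$, $\Omega_-\in\sqrt{-1}\,\mathbb R$. Let $m>1$ be $p$-th-power-free. Put
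$$K_n=\mathbb Q(\mu_{p^n}),\quad F_n=K_n^+,\quad L_\infty=\bigcup_n K_n(m^{1/p^n}),\quad \mathcal G=\mathrm{Gal}(L_\infty/\mathbb Q)=\mathbb Z_p\rtimes\mathbb Z_p^\times .$$

Let $\Gamma_0=\mathbb Z_p^\times$, $\Gamma_n=1+p^n\mathbb Z_p$ and $\Lambda_n=\mathbb Z_p[[\Gamma_n]]$. Let $O_n$ be the completed localisation of $\Lambda_n$ at $p$, taken branch by branch if $n=0$. We have norm maps $N_{i,n}:O_i\to O_n$, and the map $\varphi$ induced by $u\mapsto u^p$.

For $n\ge1$ put
$$A_n=\mathrm{Gal}(L_\infty/K_n)^{\rm ab}=H_n\times\Gamma_n,\qquad H_n=\mathbb Z/p^n .$$
Let $\rho_n$ be the representation of $\mathcal G$ induced from a faithful character of $H_n$, and let $\rho_0=1$. Every irreducible Artin representation of $\mathcal G$ has the form $\rho_n\otimes\psi$, with $\psi$ a character of $\Gamma_0$.

For an Artin representation $\tau$ of $\mathcal G$, set
$$\mathcal L(\tau)=\frac{L^{pm}(E,\tau^\vee,1)}{\gamma_p(\tfrac12,\tau^\vee\otimes\nu)\ \Omega_+^{d^+(\tau)}\Omega_-^{d^-(\tau)}} .$$
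Superscripts on $L$ denote omitted Euler factors. The character $\nu$ is unramified with $\nu(p)=\alpha/\sqrt p$, and $\gamma_p$ is the local gamma factor. This is the value in [CFKSV, Conjecture 5.7], up to conventions on duals and additive characters that do not affect the congruences.

One expects elements $a_n\in\Lambda_n$ with $\psi(a_n)=\mathcal L(\rho_n\otimes\psi)$ for all $\psi$ of finite order. The element $a_0$ is the Mazur–Swinnerton-Dyer $p$-adic $L$-function without its Euler factors at the primes $\ell\mid m$, $\ell\neq p$. Put $b_n=a_n/N_{0,n}(a_0)$ and $c_n=b_n/\varphi(b_{n-1})$. **Kato's congruences** are
$$\prod_{i=1}^nN_{i,n}(c_i)^{p^i}\equiv1\pmod{p^{2n}}\qquad(n\ge1).\tag{K}$$

Kato [Ka] proved that evaluation at the $\rho_n\otimes\psi$ identifies $K_1(\mathbb Z_p[[\mathcal G]])$ with the group of sequences in $\prod\Lambda_n^\times$ satisfying (K). The conjectures of [CFKSV] accordingly predict (K) for the $L$-functions of $E$.

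### Previous results

- Bouganis [Bo] proved the first-layer congruence for $p=3$, for a class of semistable curves.
- Delbourgo and Ward [DW] proved a weak form for semistable curves, with modulus $p^{n+1}$ in place of $p^{2n}$. Ward [Wa] extended it to higher weight, assuming that the form has no congruences.
- The first layer was tested numerically in [DD] and [DP].
- Congruences of this type are known for the Tate motive [RW, Kak] and for Hecke characters of CM fields [Ki].

To my knowledge, (K) has not been proved for all $n$ for any curve without complex multiplication.

### Results

We assume throughout:

**(Im)** The representation $\bar\rho:G_{\mathbb Q}\to\mathrm{Aut}(E[p])$ is surjective.

**(μ)** The Mazur–Swinnerton-Dyer $p$-adic $L$-function of $E$ has $\mu$-invariant zero on each of its $p-1$ branches.

Let $\Sigma\not\ni p$ be a finite set of primes containing those dividing $N$. Let $R_i$ be the universal ring for deformations of $\bar\rho|_{G_{F_i}}$ that are unramified outside $\Sigma p\infty$, have cyclotomic determinant, and have an unramified free rank one quotient at the prime $\mathfrak p_i\mid p$. Let $\wp$ be the kernel of the map $R_1\to\mathbb Z_p$ given by $E$. The module $\mathrm{Cot}_\Sigma=\wp/\wp^2$ is dual to the ordinary adjoint Selmer group over $F_1$. Put
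$$\mathcal A_\Sigma=(1-\alpha^{-2})\,\mathrm{disc}(F_1)^2\,\frac{L^\Sigma(\mathrm{Sym}^2E/F_1,2)}{(\pi\sqrt{-1}\,\Omega_+\Omega_-)^{[F_1:\mathbb Q]}} .$$
One half of the expected Bloch–Kato formula is:

**(BK)** For $\Sigma=\{\ell\mid N\}$, the group $\mathrm{Cot}_\Sigma$ is finite and $\mathrm{ord}_p\#\mathrm{Cot}_\Sigma\le\mathrm{ord}_p\mathcal A_\Sigma$.

Let $Q_n=\mathrm{Gal}(K_n/K_1)=\mathrm{Gal}(F_n/F_1)=\Gamma_1/\Gamma_n$. It acts on $A_n$ by multiplication on $H_n$. For $n\ge2$, the transfer $\mathrm{ver}:A_{n-1}\to A_n$ is $(x,u)\mapsto(px,u^p)$.

**Theorem 1.** *Assume (Im) and (μ). If $p\ge5$, assume also (BK).*

1. *There are $\Theta_n\in\mathbb Z_p[[A_n]]$ with $\chi(\Theta_n)=\mathcal L(\mathrm{Ind}_{K_n}^{\mathbb Q}\chi)$ for all $\chi$ of finite order. For $n\ge2$,*
$$\Theta_n\equiv\mathrm{ver}\,\Theta_{n-1}\pmod{\mathrm{tr}_{Q_n}\mathbb Z_p[[A_n]]}.$$
2. *The elements $a_n$ exist in $\Lambda_n\cap O_n^\times$, and (K) holds in $O_n$ for every $n$.*

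**Theorem 2.** *Keep these hypotheses, and let $\mathcal S$ be the canonical Ore set of [CFKSV].*

1. *If $a_0\in\Lambda_0^\times$, there is a unique element of $K_1(\mathbb Z_p[[\mathcal G]])$ whose value at every Artin representation $\tau$ is $\mathcal L(\tau)$.*
2. *Suppose that $\xi\in K_1(\mathbb Z_p[[\mathcal G]]_{\mathcal S})$ is a characteristic element of the dual Selmer group of $E/L_\infty$, with components $\xi_n\in O_n^\times$. If the commutative main conjectures $a_n/\xi_n\in\Lambda_n^\times$ hold for all $n$, then the non-commutative main conjecture holds for $E$ over $L_\infty$.*

**Example.** Take $E=X_0(11)$ and $p=3$. Then (Im) holds and $\alpha\equiv-1\pmod 3$. Up to sign and powers of 2, we have $L(E,1)/\Omega_+=1/5$ and $\sqrt{-3}\,L(E,\chi_{-3},1)/\Omega_-=1$. So the Mazur–Swinnerton-Dyer function is a unit, and Theorem 1 holds unconditionally for every $m$. For $m=2$ the omitted Euler factors take the values $5/2$ and $1/2$ at these two characters. Hence $X_0(11)$ has a non-commutative $3$-adic $L$-function over $\mathbb Q(\mu_{3^\infty},2^{1/3^\infty})$.

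We do not prove (BK) for $p\ge5$, nor the commutative main conjectures in Theorem 2(2).

### Method

Shah [Sh] proves norm relations in integral cohomology by lifting them to a space of functions. In that space an element is a trace exactly when its values are divisible by the orders of stabilisers, and this can be checked by counting orbits.

We apply this to $Q_n$ acting on Hilbert modular forms over $F_n$. Orbit counting gives congruences between Fourier coefficients, as in [RW]. The difficulty is to keep them after projecting to the eigenform of $E$, since the projector has denominators.

To do so we cover the Hecke algebra by a complete intersection that has a basis permuted by $Q_n$. Shah's criterion applies to the dual of this ring, and lets us divide by its residue form without losing the congruences. No multiplicity one theorem, $R=T$ theorem or period relation over $F_n$ is needed for $n>1$.

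## 2. Traces

The next lemma is the discrete case of [Sh, Theorem C].

**Lemma 3.** *Let a finite group $Q$ act on a set $X$, and trivially on an abelian group $B$. An invariant function $c:X\to B$ is a trace if and only if $c(x)\in|\mathrm{Stab}(x)|\,B$ for all $x$. If this holds, with $X$ finite and $B=\mathbb Z_p$, then $\sum_x c(x)\phi(x)\in\mathrm{tr}_QM$ for every equivariant map $\phi$ from $X$ to a $\mathbb Z_p[Q]$-module $M$.*

*Proof.* The trace of a function supported at $x$ with value $b$ is the function $|\mathrm{Stab}(x)|\,b$ on the orbit of $x$. This gives the first claim. The second follows by pushing forward along $\phi$. ∎

Fix $n$, and let $1\le i\le n$. A *tower* is a sequence of $\mathbb Z_p[Q_i]$-modules $M_i$ with equivariant maps $\iota:M_{i-1}\to M_i$. Call a sequence $x_i\in M_i$ **coherent** if
$$x_i-\iota x_{i-1}\in\mathrm{tr}_{Q_i}M_i\qquad(2\le i\le n).$$
The $x_i$ are then invariant. An invariant times a trace is a trace. Hence, in a tower of commutative rings, the coherent sequences form a ring, and the inverse of a coherent sequence of units is coherent.

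We use three towers.

* $B_i=\mathbb Z_p[[A_i]]$, with $\iota=\mathrm{ver}$.
* $\mathcal P_i=\mathbb Z_p[U,\ x_{j,\sigma}:1\le j\le r,\ \sigma\in Q_i]$. The group $Q_i$ fixes $U$ and translates the index $\sigma$. We set $\iota U=U^p$ and $\iota x_{j,\sigma}=\prod_{\sigma'\mapsto\sigma}x_{j,\sigma'}$.
* $\mathcal P_i^*=\mathrm{Hom}_{\mathbb Z_p}(\mathcal P_i,B_i)$. We set $(\iota G)(\iota\mathbf m)=\mathrm{ver}\,G(\mathbf m)$ for monomials $\mathbf m$, and $\iota G=0$ on all other monomials.

The ring $\mathcal P_i\otimes B_i$ acts on $\mathcal P_i^*$ by $(sG)(b)=G(sb)$, and $\iota(s)\iota(G)=\iota(sG)$. By Lemma 3, an invariant $G\in\mathcal P_i^*$ is a trace if and only if $G(\mathbf m)\in\mathrm{tr}_{\mathrm{Stab}(\mathbf m)}B_i$ for all $\mathbf m$. In particular, coherence in $\mathcal P^*$ passes to pointwise limits.

Let $\mathrm{pr}_i:\mathcal P_n\to\mathcal P_i$ fix $U$ and reduce the index $\sigma$. For $h\in\mathcal P_n$ put $\mathrm{Nm}_i(h)=\prod_{\sigma\in Q_i}\sigma\,\mathrm{pr}_i(h)$. Fix a homomorphism $\lambda_1:\mathcal P_1\to\mathbb Z_p$ with $\lambda_1(U)=\alpha$, and let $\lambda_i$ be its pullback to $\mathcal P_i$ under reduction of indices.

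**Lemma 4.**

1. *For $h\in\mathcal P_n$, the sequence $\mathrm{Nm}_i(h)$ is coherent.*
2. *If $s_i\in\mathcal P_i\otimes B_i$ is coherent, so is $\lambda_i(s_i)\in B_i$.*

*Proof.* We use the congruence
$$c^{p^k}\equiv c^{p^{k-1}}\pmod {p^k}\qquad(c\in\mathbb Z_p).\tag{1}$$

(1) Write $h=\sum_{a\in I}c_a\mathbf m_a$. Then $\mathrm{Nm}_i(h)$ is a sum over the functions $\phi:Q_i\to I$, with coefficient $\prod_\sigma c_{\phi(\sigma)}$. A function with stabiliser of order $p^k>1$ comes from a function $\phi'$ on $Q_{i-1}$. Its monomial is $\iota$ of the monomial of $\phi'$. The two coefficients have the form $c^{p^k}$ and $c^{p^{k-1}}$. Now apply (1) and Lemma 3.

(2) Write $s_i=\sum_{j\le i}\iota^{i-j}\mathrm{tr}_{Q_j}y_j$. By linearity it suffices to treat a single $y_j=\mathbf m\otimes b$. Its contribution to $\lambda_i(s_i)$ is $\lambda_j(\mathbf m)^{p^{i-j}}\iota^{i-j}\mathrm{tr}_{Q_j}b$. For $i=j$ this is a trace. For $i>j$, by (1), it differs from $\iota$ of the previous contribution by a $\mathbb Z_p$-multiple of
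$$p^{i-j}\iota^{i-j}\mathrm{tr}_{Q_j}b=\mathrm{tr}_{Q_i}\iota^{i-j}b.\qquad∎$$

## 3. Complete intersections with permutation bases

Suppose we are given $h_1,\dots,h_r\in\mathcal P_n$ and a coherent sequence $w_i\in\mathcal P_i$ such that, for some $d\geq 1$,
$$h_j=x_{j,1}^d+(\text{lower total degree}),\qquad w_i=U^{d|Q_i|}+(\text{lower total degree}).\tag{2}$$
Let $J_i\subset\mathcal P_i$ be generated by $w_i$ and the $\sigma\,\mathrm{pr}_i(h_j)$. Put $C_i=\mathcal P_i/J_i$, and suppose $\lambda_i(J_i)=0$.

**Proposition 5.** *There are $\Delta_i\in C_i$ with the following properties.*

1. *$b\Delta_i=\lambda_i(b)\Delta_i$ for all $b\in C_i$.*
2. *Up to a unit, $\lambda_1(\Delta_1)$ is the Jacobian determinant of $\mathrm{pr}_1h_1,\dots,\mathrm{pr}_1h_r,w_1$ at the point $\lambda_1$.*
3. *If $G_i\in\mathcal P_i^*$ is coherent and $G_i(J_i)=0$, then $G_i(\Delta_i)\in B_i$ is coherent.*

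*Proof.* **The residue form.** At level $i$, list the variables as $y_a$ and the relations as $f_a=y_a^{d_a}+\cdots$. Work with Laurent series whose total degree is bounded above and which have finitely many terms in each degree. These form a tower of rings in which the $f_a$ are invertible. Define
$$\mathrm{Res}_i(b)=\text{constant term of }\ \frac{b\cdot\mathrm{Nm}_i(x_{1,1}\cdots x_{r,1})}{w_i\,\mathrm{Nm}_i(h_1\cdots h_r)} .$$
By Lemma 4(1), the series multiplying $b$ is coherent. Hence $\mathrm{Res}_i\in\mathcal P_i^*$ is coherent.

The number $\mathrm{Res}_i(Ub)$ is the constant term of $b\prod_a(y_a/f_a)$. It vanishes if $f_a\mid b$, because every term then has a positive exponent of $y_a$.

By (2), the monomials $y^e$ with $0\le e_a<d_a$ span $C_i$. The pairing $\mathrm{Res}_i(Ubb')$ of $y^e$ with $\prod_a y_a^{d_a-1-e'_a}$ is $0$ if $|e|<|e'|$, and is $\delta_{e,e'}$ if $|e|=|e'|$. So these monomials form a basis, and
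$$C_i\longrightarrow\mathrm{Hom}(C_i,\mathbb Z_p),\qquad b\longmapsto Ub\,\mathrm{Res}_i\tag{3}$$
is an equivariant isomorphism.

Define $\Delta_i$ by $U\Delta_i\mathrm{Res}_i=\lambda_i$. This gives (1), and shows that $\Delta_i$ generates the annihilator of $\ker\lambda_i$. Write $f_a=\sum_bg_{ab}(y_b-\lambda_i(y_b))$. By Tate's lemma [SRS, Proposition 2.1], $\det(g_{ab})$ also generates this annihilator. Applying $\lambda_1$ gives (2).

**Division.** We construct a coherent sequence $s_i\in U\mathcal P_i\otimes B_i$ with $G_i=s_i\mathrm{Res}_i$. The element $s_1$ exists by (3). Given $s_{i-1}$, put
$$G'=G_i-\iota(s_{i-1})\mathrm{Res}_i.$$
This functional kills $J_i$. Modulo traces it equals $\iota(G_{i-1}-s_{i-1}\mathrm{Res}_{i-1})=0$, so it is a trace in $\mathcal P_i^*$.

The group $Q_i$ permutes the monomial basis of $C_i$, and the trace criterion is pointwise. Therefore $G'$ is also a trace in $\mathrm{Hom}(C_i,B_i)$. By (3), $G'=\mathrm{tr}_{Q_i}(Uy)\,\mathrm{Res}_i$ for some $y\in\mathcal P_i\otimes B_i$. Put $s_i=\iota s_{i-1}+\mathrm{tr}_{Q_i}(Uy)$.

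Finally, $G_i(\Delta_i)=\alpha^{-1}\lambda_i(s_i)$, which is coherent by Lemma 4(2). ∎

## 4. Relations between Hecke operators

From now on, let $\Sigma=\{\ell\mid Nm,\ \ell\ne p\}$. For $S\subset\Sigma$ put $M_S=N\prod_{\ell\in S}\ell^2$.

**Lemma 6.** *Under the hypotheses of Theorem 1, $\mathrm{ord}_p\#\mathrm{Cot}_\Sigma\le\mathrm{ord}_p\mathcal A_\Sigma$.*

*Proof.* Let $W=\mathrm{ad}^0T_pE\otimes\mathbb Q_p/\mathbb Z_p$. Allowing ramification at a good prime $v\nmid p$ multiplies the order of the Selmer group by at most $\#W(-1)^{\mathrm{Frob}_v}$. This number has the valuation of $L_v(\mathrm{Sym}^2E,2)^{-1}$. So the lemma follows from (BK).

It remains to prove (BK) for $p=3$, where $F_1=\mathbb Q$. We use the main theorem of [DFG], which applies when $p\nmid2N$ and $\bar\rho$ is absolutely irreducible on the quadratic subfield of $K_1$. In imprimitive form, it concerns the Selmer group of $W$ with the Bloch–Kato condition at $p$ and no condition at the primes dividing $N$. It says that the order of this group has the valuation of
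$$L^{N}(\mathrm{Sym}^2E,2)/(\pi\sqrt{-1}\,\Omega_+\Omega_-).$$
Passing to the ordinary condition at $p$ multiplies the order by at most $\#\mathbb Z_p/(1-\alpha^{-2})$ [DDT, Proposition 2.27]. ∎

Consider Hecke eigensystems of holomorphic Hilbert modular forms over $F_i$ of parallel weight 2, trivial central character and level $K_0(M_\Sigma\mathfrak p_i^k)$ for some $k\geq1$. We use $U=U_{\mathfrak p_i}$ and the operators $T_{\mathfrak l}$ outside $\Sigma p$. Only finitely many systems have a unit $U$-eigenvalue, since a power of $U$ lowers $k$ to 1.

Let $\mathcal M_i$ be the set of those with residual representation $\bar\rho|_{G_{F_i}}$. They are cuspidal, and the base change of $E$ is one of them. By [Wi], each $f\in\mathcal M_i$ defines a point of $R_i$, with Frobenius acting on the unramified quotient by the $U$-eigenvalue.

By restriction, each $f\in\bigcup_{i\le n}\mathcal M_i$ gives a point of $R_n$. Let $T$ be the image of $R_n$ in the product over these points. It is a finite flat local $\mathbb Z_p$-algebra, and $Q_n$ acts on it with $\sigma T_{\mathfrak l}=T_{\sigma\mathfrak l}$ and $\sigma U=U$.

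By (Im), $\bar\rho|_{G_{F_n}}$ is absolutely irreducible. Hence $T$ is generated by traces [Ca]. Schur's lemma gives a second consequence.

> (∗) The representation $\bar\rho|_{G_{F_n}}$ has only one extension to $G_{F_i}$. A lift of it to $\overline{\mathbb Q}_p$ has at most one extension with cyclotomic determinant.

Indeed, two extensions differ by a character of $p$-power order. Such a character is trivial in characteristic $p$, and is trivial whenever its square is.

By Chebotarev and (∗), we can choose primes $\mathfrak l_1,\dots,\mathfrak l_r$ of $F_n$ outside $\Sigma p$, lying over distinct primes of $F_1$ that split completely, such that:

* the $T_{\mathfrak l_j}$ generate $T$;
* every ordinary eigensystem over $F_i$ outside $\mathcal M_i$ differs residually from $E$ at the prime below some $\mathfrak l_j$.

Let $x_{j,\sigma}\in\mathcal P_i$ act as $T_{\sigma(\mathfrak l_j\cap F_i)}$, and let $\lambda_i$ be the eigensystem of $E$. We get an equivariant surjection $\mathcal P_n\to T$; call its kernel $I$. The value of $h\in\mathcal P_n$ at the point defined by $f\in\mathcal M_i$ is the eigenvalue of $\mathrm{pr}_i(h)$ on $f$. By (∗), $\mathcal P_i$ separates the elements of $\mathcal M_i$.

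Let $\mathbb F_q$ contain all the residual eigenvalues that occur, and put
$$t=U\prod_j\bigl(1-(x_{j,1}-\lambda_n(x_{j,1}))^{q-1}\bigr).$$
Then $\mathrm{Nm}_i(t)$ has a unit eigenvalue exactly on the systems in $\mathcal M_i$.

**Proposition 7.** *There are $h_j$ and $w_i$ as in §3 such that $J_i$ vanishes on $\mathcal M_i$ for every $i$, and $\mathrm{ord}_p\lambda_1(\Delta_1)\le\mathrm{ord}_p\#\mathrm{Cot}_\Sigma$.*

*Proof.* **Descent** (compare [DHI]). Let $\rho$ be the representation of $G_{F_n}$ on $V=T^2$. For $g\in G_{F_1}$, there is a unique $g$-semilinear automorphism of $V$ that

* conjugates $\rho(h)$ to $\rho(ghg^{-1})$ for all $h\in G_{F_n}$,
* reduces to $\bar\rho(g)$, and
* has a matrix whose determinant is the cyclotomic character of $g$.

Existence follows because deformations are determined by their traces [Ca], and because $1+\mathfrak m_T$ has unique square roots. Uniqueness follows from Schur's lemma. By uniqueness, these maps form a semilinear action of $G_{F_1}$ extending $\rho$.

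The ordinary quotient $Te$ of $V$ is its module of coinvariants under inertia at $\mathfrak p_n$. So the decomposition group at $\mathfrak p_1$ acts on it. Choose $g_0$ in the inertia group at $\mathfrak p_1$ whose image generates $Q_n$, and write $g_0e=ze$ with $z\in T^\times$.

At a point $f\in\mathcal M_i$, the action of $G_{F_i}$ becomes linear. By (∗) it is the representation attached to $f$. Hence $g_0^{|Q_i|}$ fixes $e$ there, that is,
$$\prod_{0\le k<|Q_i|}g_0^k(z)=1\quad\text{at every }f\in\mathcal M_i.\tag{4}$$

Let $\bar T$ be the quotient of $T$ by $z-1$ and all elements $\sigma b-b$. Over $\bar T$ the action of $G_{F_1}$ is linear, and inertia at $\mathfrak p_1$ fixes $e$. So $\bar T$ is a quotient of $R_1$, compatibly with the point defined by $E$.

**Choice of relations.** Let $\mathfrak a=\ker\lambda_1$, so that $\mathfrak a/\mathfrak a^2\simeq\mathbb Z_p^{r+1}$. Lift $z$ to $\tilde z\in\mathcal P_n$. Let $L$ and $v$ be the images of $\mathrm{pr}_1(I)$ and $\mathrm{pr}_1(\tilde z)-1$ in $\mathfrak a/\mathfrak a^2$. The quotient by $L+\mathbb Z_pv$ is the cotangent module of $\bar T$ at $E$. Thus $L+\mathbb Z_pv$ has index at most $\#\mathrm{Cot}_\Sigma$.

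Reducing this lattice modulo $p$, we see that it has a basis consisting of $r$ elements of $L$ and one element of $v+L$. Lift the former to $h_1,\dots,h_r\in I$. Change $\tilde z$ by an element of $I$ so that the latter is $v$.

Let $P_j$ and $P_U$ be the $k$-th powers of the characteristic polynomials of $x_{j,1}$ and $U$ on $T$, with $k\ge2$ large. Replace $h_j$ by $h_j+P_j(x_{j,1})$, and put
$$w_i=\mathrm{Nm}_i(\tilde z)-1+\mathrm{Nm}_i(P_U(U)).$$
Then (2) holds, and $w_i$ is coherent by Lemma 4. By (4), $J_i$ vanishes on $\mathcal M_i$. At level 1 the added terms lie in $\mathfrak a^2$. So the Jacobian has the valuation of the index of $L+\mathbb Z_pv$, and Proposition 5(2) finishes the proof. ∎

## 5. Rankin–Selberg products

We use Hida's construction [Hi], with local data suited to orbit counting. Fix $S\subset\Sigma$ containing every $\ell\mid m$ other than $p$, and write $M=M_S$. Let $\mathcal L^S$ be $\mathcal L$ with all Euler factors at $S$ omitted.

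In this section we drop the index $i$ from $F$, $K$ and $\mathfrak p$. Let $\eta$ be the quadratic character of $K/F$. Write $[\mathfrak A]\in A_i$ for the Artin symbol, and $\langle\mathfrak d\rangle=(\mathrm N\mathfrak d)^2\in\Gamma_i$ for an ideal $\mathfrak d$ of $F$ prime to $p$. Complex conjugation acts on $H_i$ by $-1$, so $[\mathfrak dO_K]=\langle\mathfrak d\rangle$ whenever the left side is defined.

Let $\chi$ be a finite-order character of $A_i$. The Hecke character $\omega=\eta\cdot\chi\langle\,\cdot\,\rangle$ is unramified outside $\mathfrak p\infty$. We use two weight one forms, with central characters $\omega$ and $\omega^{-1}$ and with coefficients
$$a(\mathfrak b,\vartheta_\chi)=\sum_{\substack{N_{K/F}\mathfrak A=\mathfrak b\\(\mathfrak A,\,pS)=1}}\chi([\mathfrak A]),\qquad
a(\mathfrak b,\mathcal E_\chi)=\sum_{\mathfrak c\mid M}\frac{\mu(\mathfrak c)}{\mathrm N\mathfrak c}\sum_{\substack{M\mid\mathfrak d\mid\mathfrak b\mathfrak c\\(\mathfrak d,p)=1}}\omega^{-1}(\mathfrak d).\tag{5}$$
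The first is a depleted theta series, with zero constant terms in these expansions. The second is an Eisenstein series, constructed below. Their product has trivial central character and level $K_0(M\mathfrak p^k)$ for large $k$.

Let $c_i(\chi)$ be the first Fourier coefficient of the component of $\vartheta_\chi\mathcal E_\chi$ in the eigenspace of $E$ on which $U=\alpha$.

**Proposition 8.** *We have $c_i(\chi)=\kappa_{i,S}\,\mathcal L^S(\mathrm{Ind}\,\chi)$, where $\kappa_{i,S}\ne0$ is independent of $\chi$. Moreover $\mathrm{ord}_p\kappa_{1,\Sigma}=-\mathrm{ord}_p\mathcal A_\Sigma$.*

*Proof.* The element $\varpi=(1-\zeta_{p^i})(1-\zeta_{p^i}^{-1})$ is a totally positive generator of $\mathfrak p$, so $\omega_{\mathfrak p}(\varpi)=1$. Let $\delta$ be the power of $\varpi$ that generates the different, and put $D=\mathrm N\delta$. We use the additive character $\mathbf e(x)=\mathbf e_{\mathbb Q}(\mathrm{Tr}(x/\delta))$, which is unramified at all finite places, and self-dual additive measures. Every sign $\pm$ below is independent of $\chi$, because $\chi$ has odd order.

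**The Eisenstein series.** At finite places take the section
$$\phi_v(g)=\omega^{-1}(\det g)|\det g|^{1/2}\int\Phi_v((0,x)g)\,\omega^{-1}(x)\,|x|\,d^\times x,$$
where
$$\Phi_v=1_{O_v}\otimes1_{O_v}\ \ (v\nmid Mp),\qquad \Phi_v=1_{MO_v}\otimes1_{O_v^\times}\ \ (v\mid M),\qquad\Phi_{\mathfrak p}=\omega1_{O_{\mathfrak p}^\times}\otimes1_{O_{\mathfrak p}} .$$
Let $\hat\Phi_v$ be the Fourier transform in the second variable. The Whittaker function of $\phi_v$ at $\mathrm{diag}(y,1)$ is
$$|y|^{1/2}\int\hat\Phi_v(x,y/x)\,\omega^{-1}(x)\,d^\times x .$$
At a real place take the weight one section with Whittaker function $y^{1/2}e^{-2\pi y/\delta_v}$. Its value at the identity is $\pm\delta_v^{1/2}/(2\pi\sqrt{-1})$. These data give the coefficients in (5).

**The global integral.** Let $\Pi$ be the automorphic representation of $E/F$, and $\Pi'$ that of $\vartheta_\chi$. Let $u\in\Pi$ be the holomorphic vector whose Kirillov function is $1_{O_v^\times}$ above $S$, is $\nu|\cdot|^{1/2}1_{O_{\mathfrak p}}$ at $\mathfrak p$, and is that of the normalised newvector elsewhere. Let $u'$ be the antiholomorphic vector with the same Kirillov functions for $\mathbf e^{-1}$, translated at $\mathfrak p$ by $w=\left(\begin{smallmatrix}0&-1\\ \varpi^k&0\end{smallmatrix}\right)$. Then
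$$c_i(\chi)=\int u'\vartheta_\chi\mathcal E_\chi\Big/\int u'u .$$

To see this, recall that the local invariant pairing is the integral of the product of Kirillov functions. Above $S$, pairing with $1_{O_v^\times}$ is evaluation at 1. At the other $v\mid N$, the space of $K_0(M)$-invariants is a line. At $\mathfrak p$, the adjoint of $U$ is $wUw^{-1}$, and the generalised $\alpha$-eigenspace is a line.

Unfold the numerator by the Rankin–Selberg method [Ja]. Compute the denominator in the same way, using the residue at $s=1$ of the spherical Eisenstein series. This gives
$$c_i(\chi)=\frac{L^{p\Sigma}(\frac12,\Pi\times\Pi'^\vee)}{2D^{1/2}L^{p\Sigma}(1,\mathrm{Ad}\,\Pi)}\prod_{v\mid p\Sigma\infty}r_v,\qquad r_v=\frac{\zeta_v(1)\Psi_v}{\zeta_v(2)I_v}.$$
Here $\Psi_v$ is the local integral of $W_{u'}W_\vartheta\phi_v$, with the maximal compact subgroup given volume 1, and $I_v$ is the local pairing of $u'$ with $u$.

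**Places dividing $M$.** On $\mathrm{GL}_2(O_v)$, the section $\phi_v$ is the indicator of $K_0(M)$, which has volume $|M|_v\zeta_v(2)/\zeta_v(1)$. Above $S$ both torus integrals equal 1, so $r_v=|M|_v$. At the other places $W_\vartheta$ is spherical. Summing over the torus then shows that $r_v$ is $L_v(\frac12,\Pi\times\Pi'^\vee)$ times a nonzero constant independent of $\chi$.

**The place $\mathfrak p$.** Substitute $g\mapsto gw^{-1}$. On $\mathrm{GL}_2(O_{\mathfrak p})$ the section becomes supported on $K_0(\mathfrak p^k)$, with value $\pm p^{k/2}$ at the identity. The Kirillov function of $w^{-1}W_\vartheta$ is supported on $O_{\mathfrak p}$. Hence
$$\frac{\zeta_{\mathfrak p}(1)}{\zeta_{\mathfrak p}(2)}\Psi_{\mathfrak p}=\pm p^{-k/2}\int(w^{-1}W_\vartheta)(\mathrm{diag}(y,1))\,\nu\omega^{-1}(y)\,d^\times y=\pm\frac{p^{-k/2}\nu(\varpi)^k}{\gamma(\frac12,\Pi'^\vee\otimes\nu,\mathbf e)}.$$
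The last step is the local functional equation, applied to the Kirillov function $1_{O_{\mathfrak p}^\times}$ of $W_\vartheta$. The functional equation for $\Pi\otimes\nu$ at $s=1$ similarly gives
$$I_{\mathfrak p}=p^{-k/2}\nu(\varpi)^k\frac{\zeta_{\mathfrak p}(1)}{\gamma(1,\nu^2,\mathbf e)}=p^{-k/2}\nu(\varpi)^kL_{\mathfrak p}(1,\mathrm{Ad}\,\Pi)(1-p\alpha^{-2})(1-\alpha^{-2}).$$
Changing the additive character and using inductivity,
$$\gamma(\tfrac12,\Pi'^\vee\otimes\nu,\mathbf e)^{-1}=\pm(\alpha^2/p)^{\mathrm{ord}_pD}\,\gamma_p(\tfrac12,\mathrm{Ind}\,\chi^{-1}\otimes\nu)^{-1}.$$

**Real places.** Up to powers of 2, $\Psi_v=\phi_v(1)\delta_v/(4\pi)$ and $I_v=(\delta_v/4\pi)^2$. So, up to sign and a power of 2,
$$\prod_{v\mid\infty}r_v=D^{-1/2}(\pi\sqrt{-1})^{[F:\mathbb Q]}.$$

Multiplying the local terms proves the first claim. For $S=\Sigma$, the constant is a $p$-adic unit times
$$\frac{(\pi\sqrt{-1}\,\Omega_+\Omega_-)^{[F:\mathbb Q]}}{(1-\alpha^{-2})\,D^2\,L^\Sigma(1,\mathrm{Ad}\,\Pi)} .$$
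For $i=1$ this is $\mathcal A_\Sigma^{-1}$. ∎

## 6. Orbit counting

**Proposition 9.** *For each $S$ as in §5, there is a coherent sequence $\theta_i^S\in B_i$ with $\chi(\theta_i^S)=\lambda_i(\Delta_i)\,c_i(\chi)$ for all $\chi$ of finite order.*

*Proof.* For a form $G$ we have
$$a(\mathfrak b,T_{\mathfrak l}G)=a(\mathfrak b\mathfrak l,G)+\mathrm N\mathfrak l\cdot a(\mathfrak b\mathfrak l^{-1},G).$$
So a power of $T_{\mathfrak l}$ is computed by walks on $\mathbb Z_{\ge0}$ that start at 0 and have steps $\pm1$.

For a monomial $\mathbf m=U^e\prod x_{j,\sigma}^{e_{j,\sigma}}\in\mathcal P_i$, let $X(\mathbf m)$ be the finite set of the following data.

* A walk of length $e_{j,\sigma}$ for each prime $\mathfrak l=\sigma(\mathfrak l_j\cap F_i)$. Put $\mathfrak b=\mathfrak p_i^e\prod\mathfrak l^{\text{endpoint}}$ and $\mathfrak e=\prod\mathfrak l^{\#\text{down steps}}$.
* An element $x\in F_i$ such that $x$ and $1-x$ are totally positive.
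* An integral ideal $\mathfrak A$ of $K_i$, prime to $pS$, of norm $x\mathfrak b$.
* A squarefree ideal $\mathfrak c\mid M$, and an ideal $\mathfrak d$ prime to $p$ with $M\mid\mathfrak d\mid(1-x)\mathfrak b\mathfrak c$.

Define an invariant element $G_i\in\mathcal P_i^*$ by
$$G_i(\mathbf m)=\sum_{X(\mathbf m)}\frac{\mathrm N\mathfrak e\ \mu(\mathfrak c)\,\eta(\mathfrak d)}{\mathrm N\mathfrak c}\ [\mathfrak A]\langle\mathfrak d\rangle^{-1}.$$
If $U\mid\mathbf m$, then by (5), $\chi(G_i(\mathbf m))$ is the first coefficient of $\mathbf m(\vartheta_\chi\mathcal E_\chi)$. The constant term of $\mathcal E_\chi$ does not contribute, because $a(\mathfrak b,\vartheta_\chi)=0$ when $\mathfrak p_i\mid\mathfrak b$.

We claim that $(G_i)$ is coherent. The group $\mathrm{Stab}(\mathbf m)$ acts on $X(\mathbf m)$. A datum with nontrivial stabiliser is fixed by $\mathrm{Gal}(F_i/F_{i-1})$. Then $x\in F_{i-1}$ and the walks descend. The ideals $\mathfrak A,\mathfrak c,\mathfrak d$ descend because they are invariant and prime to $p$. Since $x\mathfrak b$ is prime to $p$, the exponent $e=-\mathrm{ord}_{\mathfrak p_i}x$ is divisible by $p$.

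Thus such data exist only when $\mathbf m=\iota\mathbf m'$, and then they correspond bijectively to $X(\mathbf m')$. In passing from $X(\mathbf m')$ to $X(\mathbf m)$, the group element is replaced by its transfer, and the scalar weight by its $p$-th power. A datum with stabiliser of order $p^k$ descends $k$ steps. So its two weights are congruent modulo $p^k$, by (1). Lemma 3 now gives
$$G_i(\mathbf m)-(\iota G_{i-1})(\mathbf m)\in\mathrm{tr}_{\mathrm{Stab}(\mathbf m)}B_i,$$
which proves the claim.

Put $G_i^{\rm ord}=\lim_k\mathrm{Nm}_i(t)^{k!}G_i$. On each monomial the limit exists after applying any $\chi$ of finite order, hence in the compact ring $B_i$. The sequence $G_i^{\rm ord}$ is coherent by Lemma 4(1). The Hecke operators and $U$ act semisimply on ordinary cusp forms, so
$$\chi(G_i^{\rm ord}(b))=\sum_{f\in\mathcal M_i}b(f)\cdot\bigl(\text{first coefficient of the $f$-component of }\vartheta_\chi\mathcal E_\chi\bigr).$$

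By Proposition 7, $G_i^{\rm ord}$ kills $J_i$. By Proposition 5(1), $\Delta_i$ vanishes at every $f\in\mathcal M_i$ other than $E$. So $\theta_i^S=G_i^{\rm ord}(\Delta_i)$ has the stated values, and it is coherent by Proposition 5(3). ∎

## 7. Proofs of the theorems

We work in the tower of local rings $O_i[H_i]$. The augmentation $\mathrm{aug}:O_i[H_i]\to O_i\subset O_i[H_i]$ preserves coherence. We need one algebraic result, the Möbius–Wall congruence [RW, Proposition 5] for cyclic quotients.

> **(W)** For $\xi\in K_1(\mathbb Z_p[[\mathcal G]]_{\mathcal S})$, the norms of $\xi$ to $\mathrm{Gal}(L_\infty/K_i)$, projected to $A_i$, form a coherent sequence of units in $O_i[H_i]$.

**Proof of Theorem 1(1).** Let $a_0^\Sigma\in\Lambda_0$ interpolate $\mathcal L^\Sigma(\psi)$. It lies in $O_0^\times$ by (μ), since Euler factors have $\mu$-invariant zero. Put $\theta_i=\theta_i^\Sigma$ and $k_i=\lambda_i(\Delta_i)\kappa_{i,\Sigma}$. By Propositions 8 and 9,
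$$\mathrm{aug}(\theta_i)=k_i\,N_{0,i}(a_0^\Sigma).$$
The left side is integral, so $k_i\in\mathbb Z_p$. On the other hand, Lemma 6 and Propositions 7 and 8 give $\mathrm{ord}_pk_1\le0$. Hence $k_1$ is a unit.

Coherence gives $\mathrm{aug}(\theta_i)\equiv\varphi(\mathrm{aug}\,\theta_{i-1})\pmod p$. So every $k_i$ is a unit, and $\theta_i\in O_i[H_i]^\times$. The element
$$\Theta_i^\Sigma=k_i^{-1}\theta_i=\frac{\theta_i}{\mathrm{aug}\,\theta_i}\,N_{0,i}(a_0^\Sigma)$$
interpolates $\mathcal L^\Sigma(\mathrm{Ind}\,\chi)$. This sequence is coherent, by (W) applied to $a_0^\Sigma\in\Lambda_0\subset\mathbb Z_p[[\mathcal G]]$.

The Euler factor at a prime $\ell\mid N$ with $\ell\nmid m$ is a polynomial in $\mathrm{Frob}_\ell^{-1}$, and it lies in $\mathcal S$. Divide $\Theta_i^\Sigma$ by the norms of these factors. By (W), this gives a coherent sequence of units $\Theta_i\in O_i[H_i]$.

Now apply Propositions 8 and 9 with $S=\{\ell\mid m,\ \ell\ne p\}$. Since $\lambda_i(\Delta_i)\ne0$, they show that $\Theta_i$ is a scalar multiple of $\theta_i^S\in B_i$, and that it interpolates $\mathcal L(\mathrm{Ind}\,\chi)$. Since $\Lambda_i\cap p^kO_i=p^k\Lambda_i$ for all $k$, it follows that $\Theta_i\in B_i$. The same equality and Lemma 3 show that the sequence is coherent in $B_i$. ∎

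**Lemma 10.** *Let $Z_i\in O_i[H_i]^\times$ be coherent. Suppose there are $z_k\in O_k^\times$ such that $\chi(Z_i)=N_{k,i}(z_k)$ for every character $\chi$ of $H_i$ of order $p^k$. Then $(z_k)$ satisfies (K).*

*Proof.* Define $b_k$ and $c_k$ from the $z_k$. For $\chi$ faithful on $H_k$, the element $b_k=\chi(Z_k)/\mathrm{aug}\,Z_k$ is congruent to 1 modulo $\zeta_{p^k}-1$. It lies in $O_k$, so $b_k\equiv1\pmod p$. This proves (K) for $n=1$.

Let $n\ge2$. By coherence,
$$Y=\frac{Z_n/\mathrm{aug}\,Z_n}{\mathrm{ver}(Z_{n-1}/\mathrm{aug}\,Z_{n-1})}=1+y,\qquad y\in\mathrm{tr}_{Q_n}O_n[H_n].$$
We have $\mathrm{aug}\,Y=1$, and $\chi(Y)=N_{k,n}(c_k)$ for $\chi$ of order $p^k>1$.

For $x\in H_n$, the element $\mathrm{tr}[x]$ is invariant under translation by $px$. So for $x'\in\mathbb Zx$,
$$\mathrm{tr}[x']\cdot\mathrm{tr}[x]=p^{n-1}[x']\,\mathrm{tr}[x].$$
It follows that $y^k\in p^{(k-1)(n-1)}O_n[H_n]$. Since $p$ is odd, $y^k/k\in p^{n-1}O_n[H_n]$ for $k\ge2$.

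By Lemma 3, the coefficient of $y$ at $0\in H_n$ is divisible by $p^{n-1}$. The same is therefore true of $\log Y$. Fourier inversion on $H_n$ turns this into
$$p^{-n}\sum_{k=1}^n(p-1)p^{k-1}\log N_{k,n}(c_k)\in p^{n-1}O_n .$$
Thus $\sum_kp^k\log N_{k,n}(c_k)\in p^{2n}O_n$. Exponentiating gives (K). ∎

**Proof of Theorem 1(2).** By its interpolation property, $\Theta_k$ is invariant under the action of $\mathbb Z_p^\times$ on $H_k$. So for $\chi$ faithful on $H_k$, the element $a_k=\chi(\Theta_k)$ lies in $\Lambda_k\cap O_k^\times$. It interpolates $\mathcal L(\rho_k\otimes\psi)$. Artin formalism gives $\chi(\Theta_i)=N_{k,i}(a_k)$ for $\chi$ of order $p^k$. Now apply Lemma 10. ∎

**Proof of Theorem 2.** (1) We have $a_n\in\Lambda_n$ and $a_n\equiv N_{0,n}(a_0)\pmod p$. So every $a_n$ is a unit of $\Lambda_n$, and Kato's theorem applies.

(2) This is the argument of Burns and Kato. By (W) and Lemma 10, the sequence $(\xi_n)$ satisfies (K). Hence so does the sequence of units $(a_n/\xi_n)$. By Kato's theorem it comes from some $u\in K_1(\mathbb Z_p[[\mathcal G]])$. Then $u\xi$ is a characteristic element of the dual Selmer group, and its value at every Artin representation $\tau$ is $\mathcal L(\tau)$. ∎
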